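\documentclass[reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Ler}{\mathbf P}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
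\newcommand{\fS}{\mathfrak S}
\allowdisplaybreaks

\begin{document}

\title[Nonlinear fluctuations of the point vortex model]{Nonlinear fluctuations of the stochastic point vortex model out of equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $N$ Brownian point vortices on the torus with the unregularized Biot--Savart kernel and circulations of order $N^{-1/2}$. In this scaling the fluctuations act on the flow at leading order. We prove that the velocity and the density of squared circulation converge, on every time interval and with a polynomial rate, to the unique solution of a singular SPDE. It is the two-dimensional Navier--Stokes equation driven by a space-time white noise whose intensity is itself advected by the flow. We assume neither weak coupling nor closeness to an invariant measure. In particular, the independent noises of the vortices generate a common noise, and propagation of chaos holds only conditionally.
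\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

We consider the stochastic point vortex model on $\T^2=\R^2/(2\pi\ZZ)^2$,
\begin{equation}\label{vortex}
X_i(t)=x_i+\sum_{j\ne i}a_j\int_0^tK(X_i(s)-X_j(s))\,\dd s+\sqrt2B_i(t),\qquad 1\le i\le N,\quad t\in[0,T].
\end{equation}
The time $T>0$ is arbitrary, the points $x_i$ are distinct, and the $B_i$ are independent two-dimensional Brownian motions. The Biot--Savart kernel $K$ is the divergence free field of mean zero with $\operatorname{curl}K=\delta_0-(2\pi)^{-2}$. Near the origin,
\[
K(x)=\frac1{2\pi}\frac{x^\perp}{|x|^2}+K_0(x),\qquad x^\perp=(-x_2,x_1),
\]
with $K_0$ smooth and odd. Both $x_i$ and $a_i$ depend on $N$. The circulations $a_i$ may have either sign, and for some fixed $\Gamma\ge1$ they satisfy
\begin{equation}\label{scaling}
\Gamma^{-1}\le\sqrt N\,|a_i|\le\Gamma .
\end{equation}
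Our purpose is to find the limit of the vorticity, the velocity and the density of squared circulation,
\[
\omega^N_t=\sum_ia_i\delta_{X_i(t)},\qquad u^N_t=K*\omega^N_t,\qquad \rho^N_t=\sum_ia_i^2\delta_{X_i(t)} .
\]
We write $V^N=(u^N,\rho^N)$.

In the mean field scaling $a_i=1/N$, the vorticity converges to a solution of the deterministic Navier--Stokes equation \cite{Osa86,FHM14,JW18}. Wang, Zhao and Zhu \cite{WZZ23} proved that its fluctuations are Gaussian. Shao and Zhao \cite{SZ25} added an external common noise and found conditionally Gaussian fluctuations. In both works the fluctuation equation is linear, because its quadratic term carries a factor $N^{-1/2}$.

The martingale part of $\omega^N$ has size $(\sum_ia_i^2)^{1/2}$. Thus \eqref{scaling} is the scaling in which the noise and the nonlinearity both survive. It is the natural scaling for a neutral vortex gas. The total variation of $\omega^N$ is now of order $\sqrt N$, and the velocity stays of order one only through cancellations. The limit theorems that we know in this scaling \cite{Fla18,FL19,FL21,GLR24} control these cancellations by starting from an invariant measure, or from a bounded density with respect to one.

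We remove this restriction and show that the limit is the coupled system
\begin{equation}\label{limit}
\begin{aligned}
\dd\omega+u\cdot\nabla\omega\,\dd t&=\Delta\omega\,\dd t-\sqrt2\,\nabla\cdot(\sqrt\rho\,\dd W),\qquad u=K*\omega,\\
\partial_t\rho+u\cdot\nabla\rho&=\Delta\rho ,
\end{aligned}
\end{equation}
where $W$ is a cylindrical Wiener process on $L^2(\T^2;\R^2)$. For constant $\rho$ this is the Navier--Stokes equation with space-time white noise of Da Prato and Debussche \cite{DPD02}. In general $\rho$ plays the role of a local temperature, carried by the flow that it forces. The velocity is only a distribution, so the nonlinearity must be defined by a limiting procedure; see Definition \ref{def:sol}.

Let $P_t=e^{t\Delta}$, and let $C^\alpha$ denote the H\"older--Besov spaces. We call $V_0=(u_0,\rho_0)$ \emph{admissible} if $u_0$ is divergence free, has mean zero and belongs to $C^{-\alpha}$ for every $\alpha>0$, and if $\rho_0$ is a measurable function with $0<\rho_-\le\rho_0\le\rho_+<\infty$ for some constants $\rho_\pm$. Our main result is the following.

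\begin{theorem}\label{thm:main}
Let $V_0$ be admissible. Let the initial configurations be deterministic, satisfy \eqref{scaling}, and be such that
\begin{equation}\label{data}
P_{1/N}V^N_0\longrightarrow V_0\quad\text{in }C^{-\alpha}\text{ for every }\alpha>0 .
\end{equation}
Then $V^N$ converges in distribution in $C([0,T];H^{-3})$ to the unique solution $V=(u,\rho)$ of \eqref{limit} with initial value $V_0$.

More precisely, there are universal constants $\kappa,\gamma>0$ with the following property. Put $d_N=\|P_{1/N}V^N_0-V_0\|_{C^{-\kappa}}$. For each $N$ one can construct $V^N$ and $V$ on one probability space in such a way that
\[
\lim_{M\to\infty}\limsup_{N\to\infty}\PP\Big(\sup_{t\le T}\|V^N_t-V_t\|_{H^{-3}}+\|P_{1/N}V^N-V\|_{L^2(0,T;C^{-1/20})}>M(d_N+N^{-\gamma})\Big)=0 .
\]
\end{theorem}

The operator $P_{1/N}$ averages over the typical distance between neighbouring vortices. Hence \eqref{data} places no condition on the minimal distance between them. Theorem \ref{thm:main} relies on the following well-posedness result.

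\begin{theorem}\label{thm:spde}
For every admissible $V_0$ and every $T>0$, the system \eqref{limit} has a probabilistically strong solution on $[0,T]$. Solutions are pathwise unique and unique in law. As an element of $C([0,T];H^{-3})$, the solution depends continuously in probability on $u_0\in C^{-\kappa}$.
\end{theorem}

We next specialize to independent initial data, taken independent of the Brownian motions. Let $\theta>0$, and let $\mathfrak w$ be a spatial white noise independent of $W$.

\begin{corollary}\label{cor}
\begin{enumerate}
\item Let $f_0$ be a probability density bounded above and below by positive constants, and let $s_0\in L^\infty$. Let $(x_i,\xi_i)$ be i.i.d., with $x_i$ of density $f_0$, $\xi_i\in\{-1,1\}$ and $\E[\xi_i\mid x_i]=N^{-1/2}s_0(x_i)$. Take $a_i=\theta\xi_i/\sqrt N$. Then $V^N$ converges in distribution in $C([0,T];H^{-3})$ to the solution of \eqref{limit} with
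\[
\rho_0=\theta^2f_0,\qquad u_0=K*(\theta s_0f_0+\sqrt{\rho_0}\,\mathfrak w).
\]
For all $k$ and $t$, the law of $(X_1(t),\dots,X_k(t))$ converges to $\E[(\theta^{-2}\rho_t)^{\otimes k}]$. If $f_0$ is smooth and not constant, then for $k\ge2$ and all small $t>0$ this limit is not a product measure.
\item Let the $x_i$ be i.i.d.\ and uniform, and take $a_i=\theta/\sqrt N$. Then $V^N$ converges in the same sense to the solution with $\rho\equiv\theta^2/(2\pi)^2$ and $u_0=K*(\sqrt\rho\,\mathfrak w)$.
\end{enumerate}
\end{corollary}

In part (1), when $f_0$ is not constant, the initial law has relative entropy of order $N$ with respect to the invariant law with uniform positions. The vortices become conditionally independent given a random density, as in models with common noise, although no common noise was put in.

In part (2), a change of time turns \eqref{vortex} into the mean field model with viscosity $1/(\theta\sqrt N)$, observed on the time scale $\theta\sqrt N$. Here $u^N=\theta K*\eta^N$, where $\eta^N=\sqrt N(\frac1N\sum_i\delta_{X_i}-(2\pi)^{-2})$ is the fluctuation field of \cite{WZZ23,SZ25}. In this regime its limiting equation is nonlinear.

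\begin{remark}
We do not treat an additional external transport noise as in \cite{SZ25}, nor densities $\rho_0$ that vanish somewhere. Our exponent $\gamma$ is very small, and we have not tried to optimize it.
\end{remark}

\subsection{Related literature}

Vortices with signed circulations in the mean field scaling are treated in \cite{FHM14,FW24}. Recent quantitative central limit theorems for singular kernels include \cite{CN25,HZZ26}. All these results assume that $\sum_i|a_i|$ stays bounded.

The scaling \eqref{scaling} was studied by Flandoli \cite{Fla18} for inviscid vortices. He obtained white noise solutions of the Euler equation along subsequences, as well as solutions whose law has a bounded density with respect to white noise. Transport noise was added in \cite{FL19}, and Gibbs ensembles were considered in \cite{GLR24}. The closest earlier result is that of Flandoli and Luo \cite{FL21}. They derive the stationary solution of \eqref{limit} with constant $\rho$ from vortices with uniform positions and Gaussian circulations, driven by a rescaled common noise. Their proof uses the explicit law of the system at each time. In that setting the second equation of \eqref{limit} does not appear. A stochastic Navier--Stokes equation for vortices with spatially correlated noise was introduced by Kotelenez \cite{Kot95}.

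For constant $\rho$, well-posedness goes back to \cite{DPD02}; see also \cite{ZZ17}. Hairer and Rosati \cite{HR24} proved global existence for additive noise without using the invariant measure. Their argument combines a frequency splitting, in the spirit of \cite{GP02}, with the fact that the variance of the noise diverges only logarithmically. Our Proposition \ref{prop:global} adapts this idea to a non-Gaussian noise with random intensity.

The noise in \eqref{limit} is of Dean--Kawasaki type \cite{Dea96}. The Dean--Kawasaki equation for free particles has only atomic solutions \cite{KLR19}. A regularized version with the Biot--Savart kernel is studied in \cite{JSW26}. Singular SPDEs have been derived from lattice systems, for instance in \cite{BG97,MW17}. From Mourrat and Weber \cite{MW17} we borrow the idea of applying the Da Prato--Debussche decomposition to the particle system itself and estimating iterated martingale integrals. The emergence of a common noise in a diffusive scaling is known for other models \cite{ELL21,BL26}.

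\subsection{Outline of the proof and difficulties}

The relative entropy method of \cite{JW18,WZZ23,SZ25} needs a reference law that is accurate at the level of the fluctuations. No such law is available here, since $\rho$ is a random functional of the past of $\omega$. Instead we treat the vortex system as an approximate solution of \eqref{limit}. There are three difficulties.

The first is that a point vortex lies in a critical space for the Navier--Stokes equation. We filter the system at a scale $\eps$ slightly \emph{below} the typical distance $N^{-1/2}$. Since $K$ is harmonic, the filtered fields solve the nonlinear equations up to a small error governed by close encounters. We control those by an occupation time estimate on time windows of length $1/N$.

The second is that the strength of the noise is $\rho^N$, which is moved by the velocity that this noise creates. We estimate the stochastic terms using only an operator norm of the noise coefficient. The divergent part of their square is isotropic and is absorbed by the pressure. All bounds are then closed with stopping times.

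The third is that the limit has multiplicative noise and no useful invariant measure. We prove a global bound that is uniform over all bounded noise intensities. A single stability estimate then gives existence, uniqueness and, through an explicit coupling of the noises, convergence.

\subsubsection*{Organization of the paper}
Section \ref{sec:prelim} contains the notion of solution and some auxiliary results. Section \ref{sec:uniform} gives the estimates on the stochastic terms and on the vortex system. Section \ref{sec:well} contains the proofs of Theorems \ref{thm:main} and \ref{thm:spde} and of Corollary \ref{cor}.

We use the following notation.
\begin{enumerate}
\item The exponents are $p=100$, $\beta=1/20$, $\kappa=10^{-3}$, $\delta=\kappa^2/100$ and $\gamma=\delta/4$.
\item $\|\cdot\|_\alpha$ is the norm of $C^\alpha=B^\alpha_{\infty,\infty}$, $\|\cdot\|_\infty$ is the supremum norm, and $L^q_tC^\alpha=L^q(0,t;C^\alpha)$. The Littlewood--Paley blocks are $\Delta_j$, $j\ge-1$.
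\item $G_r$ is the heat kernel and $U_r=P_rK$. On the torus, $|x|$ is the distance to the origin.
\item $\Ler$ is the projection onto divergence free fields of mean zero. The traceless part of a $2\times2$ matrix $S$ is $S^\circ$, and $\otimes_s$ is the symmetrized tensor product.
\item The subscripts $u$ and $\rho$ denote the two components of a pair.
\item Constants in $\lesssim$ may depend on $T$, $\Gamma$, $\rho_\pm$, a bound for $\|u_0\|_{-\kappa}$ and the exponents involved, but not on $N$. Further dependence is shown by a subscript.
\end{enumerate}

\section{Preliminaries}\label{sec:prelim}

\subsection{Definitions of solutions}

Let $\cT f=-\sqrt2\,K*\nabla\cdot f=-\sqrt2\,\Ler f^\perp$. This operator is bounded on every $H^s$. For $V=(u,\rho)$ and $V'=(u',\rho')$, and for a pair $F=(F_u,F_\rho)$ of a matrix field and a vector field, put
\begin{gather*}
V\diamond V'=\big((u\otimes_su')^\circ,\tfrac12(u\rho'+u'\rho)\big),\qquad \cD F=-(\Ler\nabla\cdot F_u,\nabla\cdot F_\rho),\\
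\cS F(t)=\int_0^tP_{t-s}\cD F_s\,\dd s .
\end{gather*}
For smooth fields, $K*\nabla\cdot(u\omega)=\Ler\nabla\cdot(u\otimes u)^\circ$. Therefore \eqref{limit} reads
\[
\dd V=\big(\Delta V+\cD(V\diamond V)\big)\dd t+\big(\cT(\sqrt\rho\,\dd W),0\big).
\]
The mean of $\omega$ is conserved and plays no role.

Fix a stochastic basis carrying $W$. Let $\fS$ be the set of progressively measurable random fields $\sigma$ with $\rho_-\le\sigma\le\rho_+$. For $\sigma\in\fS$ define
\[
Z[\sigma]_t=\Big(P_tu_0+\int_0^tP_{t-s}\cT(\sqrt{\sigma_s}\,\dd W_s),\ P_t\rho_0\Big).
\]

\begin{definition}\label{def:sol}
An adapted process $V=(u,\rho)$ with $\rho\in\fS$ is a \emph{solution} of \eqref{limit} if the following hold.
\begin{enumerate}
\item The process $Y=V-Z[\rho]$ belongs to $C([0,T];C^{1/2})$ almost surely.
\item We have $Y=\cS(V\diamond V)$, where $V\diamond V=\lim_{r\downarrow0}P_rV\diamond P_rV$ in probability in $L^p_TC^{-2\beta}$.
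\end{enumerate}
It is \emph{probabilistically strong} if it is adapted to the normal filtration generated by $W$.
\end{definition}

Lemma \ref{lem:frozen} will show that the limit in (2) exists whenever (1) holds.

\subsection{The stochastic point vortex model}

The next lemma is classical in the plane \cite{Tak85}. We include a proof along the lines of \cite{DP82}.

\begin{lemma}
For distinct initial points, \eqref{vortex} has a unique global strong solution, and almost surely no two vortices collide.
\end{lemma}

\begin{proof}
It suffices to exclude collisions. Write $X_{ij}=X_i-X_j$, and let $\tau_r$ be the first time at which some $|X_{ij}|$ is at most $r$. Mollify $K$ with a radial bump supported in $B(0,r)$. Since $K$ is harmonic away from $0$, this does not change the dynamics before $\tau_r$. The mollified dynamics preserves the Lebesgue measure.

Let $\varphi\ge0$ be smooth away from $0$ and equal to $-\log|x|$ near $0$. Both $\Delta\varphi$ and $\nabla\varphi\cdot K$ are bounded on $\T^2\setminus\{0\}$. Hence, before $\tau_r$, the drift of $\sum_{i\ne j}\varphi(X_{ij})$ is at most
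\[
C_N\Big(1+\sum_{i,j,k\text{ distinct}}|X_{ij}|^{-1}|X_{ik}|^{-1}\Big),
\]
which is Lebesgue integrable. For uniformly distributed initial points we obtain $\PP(\tau_r\le T)\log(1/r)\le C_{N,T}$. So there is no collision for almost every initial configuration.

Now start from any configuration of distinct points, and kill the process when it leaves a small neighbourhood of that configuration. By Girsanov's theorem, its law at time $t>0$ is absolutely continuous. We conclude by the Markov property, letting $t\downarrow0$.
\end{proof}

\subsection{Besov spaces}

We use the following standard facts; see \cite[Chapter 2]{BCD11}. Times are restricted to a bounded interval.

If $-\alpha'<\alpha<0$, then $\|fg\|_\alpha\lesssim\|f\|_{\alpha'}\|g\|_\alpha$. Moreover,
\begin{equation}\label{products}
\|fg\|_{H^{-3\beta}}\lesssim\|f\|_{H^{1/2}}\|g\|_{-2\beta},\qquad
|\langle g,|f|^2\rangle|\lesssim\|g\|_{-2\beta}\|f\|_{L^2}\|f\|_{H^{1/2}} .
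\end{equation}
The second bound follows by duality from $\||f|^2\|_{B^{1/2}_{1,\infty}}\lesssim\|f\|_{L^2}\|f\|_{H^{1/2}}$. Bernstein's inequality gives
\begin{equation}\label{bernstein}
\|f\|_\alpha^q\lesssim\sum_j2^{j(2+\alpha q)}\|\Delta_jf\|_{L^q}^q .
\end{equation}

In the H\"older and Sobolev scales, $P_r$ gains $\alpha>0$ derivatives at the cost $r^{-\alpha/2}$. Also $\|P_rf\|_\infty\lesssim r^{-\alpha/2}\|f\|_{-\alpha}$, and $\|f-P_rf\|_{\alpha'-\alpha}\lesssim r^{\alpha/2}\|f\|_{\alpha'}$ for $0\le\alpha\le2$. In particular,
\begin{equation}\label{schauder}
\|\cS F(t)\|_{1/2}\lesssim\int_0^t(t-s)^{-4/5}\|F_s\|_{-2\beta}\,\dd s\lesssim t^{1/10}\|F\|_{L^{10}_tC^{-2\beta}} .
\end{equation}
In the same way, $\cS F\in C([0,T];C^{3/5})$ and
\begin{equation}\label{timeholder}
\|\cS F(t)-\cS F(s)\|_\infty\lesssim(t-s)^{1/10}\|F\|_{L^{10}_tC^{-2\beta}},\qquad s\le t .
\end{equation}

Finally, with $\Phi_j(x)=4^j(1+2^j|x|)^{-3}$,
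\begin{equation}\label{kernels}
2^j|\nabla^n\Delta_jU_r|+|\nabla^n\Delta_jG_r|\lesssim2^{jn}e^{-c4^jr}\Phi_j .
\end{equation}
Summing over $j$ gives $|\nabla U_r(x)|\lesssim(\sqrt r+|x|)^{-2}$.

\begin{lemma}\label{lem:kernel}
Let $0<\lambda\lesssim1$, and let $\mathsf k$ satisfy $\int\mathsf k=0$ and $|\mathsf k(x)|\le(\lambda+|x|)^{-4}$. Let $\mu$ be a signed measure with $|\mu|(B(x,\lambda))\le m\lambda^2$ for all $x$. Then $\|\mathsf k*\mu\|_{-2\beta}\lesssim m\lambda^{2\beta-2}$.
\end{lemma}

\begin{proof}
We have $\|\mathsf k*\mu\|_\infty\lesssim m\lambda^{-2}$, which is enough for the blocks with $2^j\lambda\ge1$. If $2^j\lambda<1$, then $\|\nabla\Delta_j\mu\|_\infty\lesssim m2^j$. Since $\int\mathsf k=0$ and $\int|x||\mathsf k|\lesssim\lambda^{-1}$, it follows that $\|\Delta_j(\mathsf k*\mu)\|_\infty\lesssim m2^j\lambda^{-1}$.
\end{proof}

\section{Uniform estimates}\label{sec:uniform}

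\subsection{Estimates on the stochastic terms}

We treat the particle noise and the limiting noise in one framework. Let $\cW$ be a cylindrical Wiener process on a separable Hilbert space $\cH$. A \emph{coefficient} is a progressively measurable, bounded family of linear maps $A_t:H^\kappa(\T^2;\R^3)\to\cH$. We write $\|A_t\|$ for the operator norm.

Let $f$ be a progressively measurable process with values in $C^{-\beta}(\T^2;\R^3)$, and let $r\in[0,1]$. We define an $\R^3$-valued distribution $\cI[A]$ and a matrix-valued distribution $\cJ_r[f,A]$ by
\begin{align*}
\langle\cI[A]_t,\phi\rangle&=\int_0^t\langle A_sP_{t-s}\phi,\dd\cW_s\rangle,\\
\langle\cJ^{ab}_r[f,A]_t,\phi\rangle&=\int_0^t\big\langle A_s\big(P_{t-s+r}(\phi\,P_{t-s+r}f^a_s)\,\mathbf e_b\big),\dd\cW_s\big\rangle .
\end{align*}
Here $(\mathbf e_b)$ is the standard basis of $\R^3$, and $\phi$ is scalar in the second line.

\begin{lemma}\label{lem:stoch}
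Let $q\ge p$, and let $\tau\le T$ be a stopping time. Uniformly in $r\in[0,1]$,
\[
\E\int_0^\tau\|\cI[A]\|_{-\beta}^q\,\dd t\lesssim\E\int_0^\tau\|A\|^q\,\dd t,\qquad
\E\int_0^\tau\|\cJ_r[f,A]\|_{-2\beta}^q\,\dd t\lesssim\E\int_0^\tau\|A\|^q\|f\|_{-\beta}^q\,\dd t .
\]
If the last expression is finite, then $\cJ_r[f,A]\to\cJ_0[f,A]$ in the corresponding norm as $r\downarrow0$.
\end{lemma}

\begin{proof}
Replacing $A$ by $A\mathbf 1_{[0,\tau]}$, we may take $\tau=T$. Let $\varphi_j$ be a translate of the kernel of $\Delta_j$. Then $\|\varphi_j\|_{L^1}\lesssim1$ and $\|\varphi_j\|_{L^2}\lesssim2^j$. Hence, for bounded $\psi$ and $\nu\in(0,1)$,
\[
\|P_s(\varphi_j\psi)\|_{H^\kappa}\lesssim s^{-\kappa/2}\min(2^j,s^{-1/2})\|\psi\|_\infty\le2^{j\nu}s^{(\nu-\kappa-1)/2}\|\psi\|_\infty .
\]
Take $\nu=3\beta/2$ and $\psi=P_{t-s+r}f^a_s$. The Burkholder--Davis--Gundy inequality gives
\[
\E|\Delta_j\cJ_r(t,x)|^q\lesssim2^{j\nu q}\,\E\Big(\int_0^t(t-s)^{\nu-\kappa-\beta-1}\|A_s\|^2\|f_s\|_{-\beta}^2\,\dd s\Big)^{q/2}.
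\]
The kernel is integrable because $\nu>\kappa+\beta$. Integrate in $(t,x)$ using Young's inequality, and sum over $j$ using \eqref{bernstein} and $\nu+2/q<2\beta$. This proves the second bound. The convergence follows from dominated convergence in the same estimates. For the first bound take $\psi=1$ and $\nu=\beta/2$, and note that $\nu>\kappa$ and $\nu+2/q<\beta$.
\end{proof}

Let $Z=PV_0+\cI[A]$, where $(PV_0)_t=P_tV_0$ and $V_0\in C^{-\kappa}$ is deterministic. For $r>0$, the process $s\mapsto P_{t-s+r}Z_s(x)$ is a martingale. It\^o's product rule and the stochastic Fubini theorem give
\begin{equation}\label{square}
(P_rZ_t)^{\otimes2}=(P_{t+r}V_0)^{\otimes2}+\cJ_r[Z,A]_t+\cJ_r[Z,A]_t^{\mathsf T}+\cC_r(t),
\end{equation}
where
\[
\cC_r^{ab}(t,x)=\int_0^t\big\langle A_s(G_{t-s+r}(x-\cdot)\mathbf e_a),A_s(G_{t-s+r}(x-\cdot)\mathbf e_b)\big\rangle\,\dd s .
\]
Let $\pi$ be the linear map on $3\times3$ matrices for which $V\diamond V'=\pi(V\otimes V')$.

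\begin{definition}\label{def:approx}
Let $V_0\in C^{-\kappa}$ be deterministic and let $A$ be a coefficient. Let $\cC$ be a progressively measurable process in $L^p_TC^{-2\beta}$, and let $\cE$ be a continuous adapted process in $C^{1/2}$. Put
\begin{equation}\label{enhanced}
Z=PV_0+\cI[A],\qquad \ZZ=PV_0\diamond PV_0+2\pi\cJ_0[Z,A]+\cC .
\end{equation}
We call $Z+Y$ an \emph{approximate solution} with data $(V_0,A,\cC,\cE)$ if $Y$ is adapted, continuous in $C^{1/2}$, and
\begin{equation}\label{Yeq}
Y=\cS(Y\diamond Y+2Y\diamond Z+\ZZ)+\cE .
\end{equation}
\end{definition}

The process $Z[\sigma]$ corresponds to $\cW=W$ and $A[\sigma]\phi=\sqrt\sigma\,\cT^*\phi_u$. Define
\[
\Sigma_r=\sum_{k=1}^2\partial_kU_r\otimes\partial_kU_r,\qquad
\cC[\sigma]_t=\Big(2\int_0^t\Sigma^\circ_{t-s}*\sigma_s\,\dd s,\ 0\Big).
\]
Let $\ZZ[\sigma]$ be given by \eqref{enhanced} with $A=A[\sigma]$ and $\cC=\cC[\sigma]$.

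\begin{lemma}\label{lem:frozen}
Let $\sigma,\sigma'\in\fS$, and write $Z=Z[\sigma]$ and $\ZZ=\ZZ[\sigma]$.
\begin{enumerate}
\item We have $\E\|Z\|^{2p}_{L^{2p}_TC^{-\beta}}+\E\|\ZZ\|^p_{L^p_TC^{-2\beta}}\lesssim1$. Moreover, $P_rZ\diamond P_rZ\to\ZZ$ in $L^p(\Omega;L^p_TC^{-2\beta})$ as $r\downarrow0$.
\item For every $\lambda\ge2$ there is a process $H^\lambda$ such that
\[
|P_{\lambda^{-2}}Z_u|^2\le c_0\log\lambda+H^\lambda,\qquad \E\|H^\lambda\|^p_{L^p_TC^{-2\beta}}\lesssim1,
\]
where $c_0$ depends only on $\rho_+$ and $T$.
\item We have $\|A[\sigma]_t-A[\sigma']_t\|\lesssim\|\sigma_t-\sigma'_t\|_\infty$ and
\[
\|\cC[\sigma]_t-\cC[\sigma']_t\|_{-2\beta}\lesssim\int_0^t(t-s)^{\beta-1}\|\sigma_s-\sigma'_s\|_\infty\,\dd s .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By Parseval's identity, $\int\Sigma_r$ is a multiple of $\sum_{n\ne0}e^{-2r|n|^2}|n|^{-2}n^\perp\otimes n^\perp$. This symmetric matrix commutes with the rotation by a right angle, so it is a multiple of the identity. Thus $\int\Sigma^\circ_r=0$, and Lemma \ref{lem:kernel} gives
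\begin{equation}\label{Sigma}
\|\Sigma^\circ_r*f\|_{-2\beta}\lesssim r^{\beta-1}\|f\|_\infty .
\end{equation}
Together with $\sigma,\sigma'\ge\rho_-$, this proves (3).

The only nonzero block of $\cC_r$ in \eqref{square} is the velocity block $2\int_0^t\Sigma_{t-s+r}*\sigma_s\,\dd s$. By \eqref{Sigma} and dominated convergence, $\pi\cC_r\to\cC[\sigma]$. Also $\|P_{t+r}V_0\|_\infty^2\lesssim t^{-\kappa}$, which belongs to $L^{2p}(0,T)$. Now (1) follows from \eqref{square} and Lemma \ref{lem:stoch}.

For (2), take the trace of the velocity block of \eqref{square} with $r=\lambda^{-2}$. The contribution of $\cC_r$ is at most $2\rho_+\int_0^T\|\nabla U_{s+r}\|_{L^2}^2\,\dd s\le c_0\log\lambda$. Let $H^\lambda$ be the sum of the other terms, and apply Lemma \ref{lem:stoch}.
\end{proof}

If $V=Z+Y$ with $Y\in C([0,T];C^{1/2})$, then part (1) gives $V\diamond V=Y\diamond Y+2Y\diamond Z+\ZZ$. So the solutions of \eqref{limit} are exactly the approximate solutions $(u,\rho)$, $\rho\in\fS$, with data $(V_0,A[\rho],\cC[\rho],0)$.

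\subsection{The filtered vortex system}

For the rest of this section we work under the assumptions of Theorem \ref{thm:main}, and $N$ is large. Put
\[
\eps=N^{-1/2-\delta},\qquad L=N^{\delta/100}.
\]
Let $\chi=\eps^{-2}\chi^1(\cdot/\eps)$, where $\chi^1$ is a fixed smooth radial probability density supported in the unit ball. A bar denotes convolution with $\chi$. Thus $\bar V=(\bar u,\bar\rho)=\chi*V^N$, $\bar\omega=\chi*\omega^N$ and $\bar K=\chi*K$. Write
\[
\chi_i=\chi(\cdot-X_i),\qquad X_{ij}=X_i-X_j,\qquad b_i=\sum_{j\ne i}a_jK(X_{ij}).
\]
It\^o's formula gives
\begin{align*}
\dd\bar\omega&=\big(\Delta\bar\omega-\nabla\cdot(\bar u\bar\omega)+E_\omega\big)\dd t-\sqrt2\sum_ia_i\nabla\chi_i\cdot\dd B_i,
&E_\omega&=\sum_ia_i\nabla\cdot\big((\bar u-b_i)\chi_i\big),\\
\dd\bar\rho&=\big(\Delta\bar\rho-\nabla\cdot(\bar u\bar\rho)+E_\rho\big)\dd t-\sqrt2\sum_ia_i^2\nabla\chi_i\cdot\dd B_i,
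&E_\rho&=\sum_ia_i^2\nabla\cdot\big((\bar u-b_i)\chi_i\big).
\end{align*}
The noise corresponds to $\cW=(B_i)_i$, $\cH=\R^{2N}$ and the coefficient
\begin{equation}\label{AN}
A^N\phi=\Big(a_i(\chi*\cT^*\phi_u)(X_i)+\sqrt2\,a_i^2(\chi*\nabla\phi_\rho)(X_i)\Big)_{1\le i\le N}.
\end{equation}
This coefficient is smoothing, so \eqref{square} also holds with $r=0$. Therefore $\bar V=Z^N+Y^N$ is an approximate solution with data $(\bar V_0,A^N,\cC^N,\cE^N)$, where
\begin{align}
\cC^N_t&=2\int_0^t\Big(\widetilde\Sigma^\circ_{t-s}*\rho^N_s,\ \ \Theta_{t-s}*\sum_ia_i^3\delta_{X_i(s)}\Big)\dd s,\label{CN}\\
\cE^N_t&=\int_0^tP_{t-s}\big(K*E_\omega(s),E_\rho(s)\big)\,\dd s .\notag
\end{align}
Here $\widetilde\Sigma_r=\sum_k\partial_k\bar U_r\otimes\partial_k\bar U_r$ and $\Theta_r=\sum_k\partial_k\bar U_r\,\partial_k\bar G_r$. With $\lambda=\sqrt r+\eps$, we have
\begin{equation}\label{barkernels}
|\nabla\bar U_r(x)|+\lambda|\nabla\bar G_r(x)|\lesssim(\lambda+|x|)^{-2}.
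\end{equation}

We measure close encounters by
\[
g(x)=\min\Big(\frac1{|x|},\frac\eps{|x|^2}\Big),\qquad e_i=\frac1{\sqrt N}\sum_{j\ne i}g(X_{ij}).
\]

\begin{lemma}\label{lem:subgrid}
We have $|b_i|\le\|\bar u\|_\infty+Ce_i$ and
\begin{equation}\label{Estrong}
|E_\omega|+|\nabla E_\rho|\lesssim\frac1{N\eps^4}\sum_ie_i\mathbf 1_{B(X_i,\eps)} .
\end{equation}
Moreover, for smooth $\phi$,
\begin{equation}\label{Eweak}
|\langle E_\omega,\phi\rangle|\lesssim\frac1N\sum_ie_i\sup_{B(X_i,2\eps)}|\nabla^2\phi|,\qquad
|\langle E_\rho,\phi\rangle|\lesssim\frac1N\sum_ie_i\sup_{B(X_i,2\eps)}|\nabla\phi| .
\end{equation}
\end{lemma}

\begin{proof}
Near the origin, $\bar K-K_0$ is $x^\perp$ times a radial function, so $\nabla\cdot((\bar K-K_0)\chi)=0$. In $E_\omega$ and $E_\rho$ we may therefore replace $\bar u-b_i$ by
\[
w_i=a_iK_0(\cdot-X_i)+\sum_{j\ne i}a_jw_{ij},\qquad w_{ij}=\bar K(\cdot-X_j)-K(X_{ij}).
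\]
We claim that $\eps^n|\nabla^nw_{ij}|\lesssim g(X_{ij})$ on $B(X_i,\eps)$ for $n\le2$. If $|X_{ij}|\le4\eps$, this follows from $|\nabla^n\bar K|\lesssim\eps^{-1-n}$ and $|K(x)|\lesssim1/|x|$. If $|X_{ij}|>4\eps$, it follows from the mean value property, which gives $\bar K=K$ outside $B(0,\eps)$. Since $g\gtrsim\eps$ on the torus and $K_0(0)=0$, we obtain
\[
\eps^n|\nabla^nw_i|\lesssim e_i\quad\text{on }B(X_i,\eps),\qquad n\le2 .
\]
Now $\bar u(X_i)-b_i=w_i(X_i)$ and $\sqrt N\eps\le1$. This gives the bound on $b_i$, the bound \eqref{Estrong}, and the second bound in \eqref{Eweak}.

For the first bound in \eqref{Eweak}, let $M_i=\sup_{B(X_i,2\eps)}|\nabla^2\phi|$. In $\langle E_\omega,\phi\rangle=-\sum_ia_i\int\nabla\phi\cdot w_i\,\chi_i$, replace $\nabla\phi$ by $\nabla\phi(X_i)$. The error is $O(N^{-1/2}\eps\sum_ie_iM_i)$, which is acceptable. The term with $K_0$ then vanishes by oddness.

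Let $\widetilde K=\chi*\chi*K-K$. It is odd, is supported in $B(0,2\eps)$, and is $O(1/|x|)$. Symmetrizing as in \cite{Sch96}, the remaining term equals
\[
-\frac12\sum_{i\ne j}a_ia_j\big(\nabla\phi(X_i)-\nabla\phi(X_j)\big)\cdot\widetilde K(X_{ij})=O\Big(\frac1N\sum_{i\ne j}\mathbf 1_{\{|X_{ij}|\le2\eps\}}M_i\Big).
\]
We conclude using $\mathbf 1_{\{|x|\le2\eps\}}\le4\eps g(x)$ and $\sqrt N\eps\le1$.
\end{proof}

\subsection{Close encounters and the local density}

Let $m_t=\|P_{1/N}\bar\rho_t\|_\infty$. This is a continuous process. It is comparable to the largest number of vortices in a ball of radius $N^{-1/2}$. Hence, whenever $m_t\le L^7$,
\begin{equation}\label{morrey}
\rho^N_t(B(x,r))\lesssim
\begin{cases}L^7r^2,&r\ge N^{-1/2},\\ N^{3\delta}r^2,&r\ge\eps,\end{cases}
\qquad\qquad\|\bar\rho_t\|_\infty\lesssim N^{3\delta}.
\end{equation}
By \eqref{data}, $m_0\lesssim\|P_{2/N}\rho^N_0\|_\infty\lesssim_\alpha N^{\alpha/2}$ for every $\alpha>0$. In particular, $m_0\le L$ for large $N$.

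Whenever $m_t\le L^7$, the two filters are interchangeable:
\begin{equation}\label{filters}
\|\bar V_t-P_{1/N}V^N_t\|_{-\kappa}\lesssim N^{3\delta-\kappa/2}\le N^{-\delta}.
\end{equation}
Indeed, $\mathsf k=\chi-G_{1/N}$ is even, has mean zero, and satisfies $\int|x|^2|\mathsf k|\lesssim1/N$. So \eqref{morrey} gives
\[
\|\Delta_j(\mathsf k*\rho^N_t)\|_\infty\lesssim N^{3\delta}\min(1,4^j/N).
\]
For $u^N_t$ the same bound holds with an extra factor $2^{-j}\sqrt N$, because $|\omega^N|\lesssim\sqrt N\rho^N$. These two bounds imply \eqref{filters}.

For $R\ge1$ define the stopping times
\begin{align*}
\tau^N_R&=T\wedge\inf\big\{t:\|Y^N_t\|_{1/2}+\|Z^N\|_{L^{2p}_tC^{-\beta}}\ge R\big\},\\
\vartheta^N&=\inf\big\{t\le T:\ m_t\ge L^7\ \text{ or }\ \|\cE^N_t\|_{1/2}\ge N^{-\gamma}\big\},
\end{align*}
with $\inf\emptyset=\infty$. The main result of this section says that the microscopic bounds do not fail before the macroscopic ones.

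\begin{proposition}\label{prop:micro}
For every $R\ge1$, $\PP(\vartheta^N\le\tau^N_R)\to0$ as $N\to\infty$.
\end{proposition}

In the rest of this section, $\tau=\tau^N_R\wedge\vartheta^N$. For $t_k=k/N\le\tau$, let $I_k=[t_k,t_{k+1}\wedge\tau]$.

\begin{lemma}\label{lem:window}
With probability tending to one, for all $i$ and all $k$ with $t_k\le\tau$,
\[
\sup_{t\in I_k}|X_i(t)-X_i(t_k)|\le2LN^{-1/2},\qquad\int_{I_k}e_i\,\dd t\lesssim L^{10}N^{-1-\delta}.
\]
\end{lemma}

\begin{proof}
Let $\Lambda=1+\log(1/\eps)$. On $B(0,1)$ define $f(x)=F(|x|)$, where $F(0)=0$ and
\[
F'(r)=1\quad(r\le\eps),\qquad F'(r)=\frac\eps r\Big(1+\log\frac r\eps\Big)\quad(r\ge\eps).
\]
The function $f$ is $C^2$ away from $0$, and
\[
\Delta f=g,\qquad0\le f\lesssim\eps\Lambda^2,\qquad|\nabla f|\le1,\qquad|\nabla f|^2\le\eps\Lambda^2g .
\]
Consider the martingales
\[
M^{ijk}_t=\sqrt2\int_{t_k}^t\mathbf 1_{\{|X_{ij}|<1\}}\nabla f(X_{ij})\cdot\dd(B_i-B_j).
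\]
Their quadratic variation is at most $4\eps\Lambda^2\int_{t_k}^tg(X_{ij})\,\dd s$. Apply the exponential martingale inequality with parameter $(2\eps\Lambda^2)^{-1}$. Outside an event of probability $e^{-\Lambda^2}$, it gives
\begin{equation}\label{expmart}
-M^{ijk}_t\le\int_{t_k}^tg(X_{ij})\,\dd s+2\eps\Lambda^4\qquad\text{for all }t\ge t_k .
\end{equation}
By a union bound, with probability tending to one, \eqref{expmart} holds for all $i,j,k$, and $|B_i(t)-B_i(t_k)|\le LN^{-1/2}$ for all $i$, $k$ and $t\in[t_k,t_{k+1}]$. We work on this event.

Fix $k$, and let $S(t)=\max_i\int_{t_k}^t|b_i|\,\dd s$. Suppose that $t\in I_k$ and $S(t)\le\eps$. Then no vortex moves by more than $2LN^{-1/2}$ during $[t_k,t]$. Fix $i$, and call $j\ne i$ \emph{near} if $|X_{ij}(t_k)|\le5LN^{-1/2}$. By \eqref{morrey}, there are $O(L^9)$ near indices. For each of them, It\^o's formula gives
\[
2\int_{t_k}^tg(X_{ij})\,\dd s\le f(X_{ij}(t))+2S(t)-M^{ijk}_t .
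\]
By \eqref{expmart}, it follows that $\int_{t_k}^tg(X_{ij})\,\dd s\lesssim\eps\Lambda^4\le\eps L$.

The other indices satisfy $|X_{ij}(s)|\ge|X_{ij}(t_k)|/5$ on $[t_k,t]$. By \eqref{morrey}, they contribute $O(\eps L^7N\log N)$ to $\sum_jg(X_{ij}(s))$. Altogether,
\[
\int_{t_k}^te_i\,\dd s\lesssim N^{-1/2}\eps L^{10}=L^{10}N^{-1-\delta}.
\]

Next, $\|\nabla\bar u\|_\infty\lesssim\sqrt N\eps^{-2}\le N^2$. Splitting frequencies at $N^2$ gives $\|\bar u\|_\infty\lesssim N^{2\beta}\|\bar u\|_{-\beta}+1$. Since $\tau\le\tau^N_R$, H\"older's inequality yields
\[
\int_{I_k}\|\bar u\|_\infty\,\dd s\lesssim RN^{2\beta+1/(2p)-1}\le RN^{-3/4}.
\]
By Lemma \ref{lem:subgrid}, $S(t)\lesssim RN^{-3/4}$. So $S(t)\le\eps/2$ for large $N$. As $S$ is continuous and $S(t_k)=0$, the assumption $S(t)\le\eps$ holds throughout $I_k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:micro}]
We show that, with probability tending to one, both inequalities in the definition of $\vartheta^N$ fail at time $\tau$.

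\emph{Step 1: the density.} Let $\cI_\rho$ be the density component of $\cI[A^N\mathbf 1_{[0,\tau]}]$. By \eqref{barkernels} and \eqref{morrey}, the stochastic integral $P_{1/(2N)}\cI_\rho(t_k,x)$ has quadratic variation
\[
2\sum_ia_i^4\int_0^{t_k\wedge\tau}|\nabla\bar G_{t_k-s+1/(2N)}(x-X_i(s))|^2\,\dd s\lesssim\frac{L^7}N\int_0^{t_k}\frac{\dd s}{(t_k-s+1/N)^2}\lesssim L^7 .
\]
The norm of $P_{1/(2N)}:L^q\to L^\infty$ is $O(N^{1/q})$. Hence $\E\|P_{1/N}\cI_\rho(t_k)\|_\infty^q\lesssim_qNL^{7q/2}$ for every $q\ge2$. Taking $q$ large, we find that $\max_k\|P_{1/N}\cI_\rho(t_k)\|_\infty\le L^{9/2}$ with probability tending to one.

For $t\le\tau$ we have $\bar\rho_t=P_t\bar\rho_0+\cI_\rho(t)+Y^N_\rho(t)$. Thus $m_{t_k}\le L+L^{9/2}+CR$ for all $t_k\le\tau$. The displacement bound of Lemma \ref{lem:window} gives $m_t\lesssim L^2m_{t_k}$ on $I_k$. So $m_\tau\lesssim L^{13/2}$, and $m_\tau<L^7$ for large $N$.

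\emph{Step 2: the error term.} Consider the space-time measure
\[
\mathfrak m(\dd s,\dd y)=\frac1N\mathbf 1_{[0,\tau]}(s)\sum_ie_i(s)\,\delta_{X_i(s)}(\dd y)\,\dd s .
\]
By Lemma \ref{lem:window}, $O(L^9)$ vortices visit a given ball of radius $N^{-1/2}$ during $I_k$. Therefore
\begin{equation}\label{box}
\mathfrak m\big([t_k,t_{k+1}]\times B(x,N^{-1/2})\big)\lesssim L^{19}N^{-2-\delta}\le N^{-2-\delta/2}.
\end{equation}
Let $t\le\tau$. If $2^j\le\sqrt N$, then \eqref{Eweak} and \eqref{kernels} give
\[
|\Delta_j\cE^N_t(x)|\lesssim2^j\int_{s\le t}e^{-c4^j(t-s)}\Phi_j(x-y)\,\mathfrak m(\dd s,\dd y)\lesssim2^{-j}N^{-\delta/2}.
\]
In the last step we used that the integrand varies by a bounded factor on each box in \eqref{box}.

If $2^j>\sqrt N$, we use \eqref{Estrong}. For the density component we first write $\Delta_jG_r=\operatorname{curl}\Delta_jU_r$ and integrate by parts. Since $\Phi_j*\mathbf 1_{B(0,\eps)}(x)\lesssim(1+\sqrt N|x|)^{-3}$, we get
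\[
|\Delta_j\cE^N_t(x)|\lesssim\frac{2^{-j}}{\eps^4}\int_{s\le t}\frac{e^{-cN(t-s)}}{(1+\sqrt N|x-y|)^3}\,\mathfrak m(\dd s,\dd y)\lesssim2^{-j}N^{4\delta}.
\]
Hence $\|\cE^N_\tau\|_{1/2}\lesssim N^{-\delta/2}+N^{4\delta-1/4}$. This is smaller than $N^{-\gamma}$ for large $N$.
\end{proof}

\section{Well-posedness of the limit SPDE and convergence}\label{sec:well}

\subsection{Global bounds}

We first solve the equation with a prescribed noise intensity.

\begin{proposition}\label{prop:global}
For $\sigma\in\fS$, equation \eqref{Yeq} with $Z=Z[\sigma]$, $\ZZ=\ZZ[\sigma]$ and $\cE=0$ has a unique solution $Y[\sigma]\in C([0,T];C^{1/2})$. It is adapted, and $\rho[\sigma]:=P\rho_0+Y[\sigma]_\rho$ belongs to $\fS$. Moreover, the stopping times
\[
\tau_R[\sigma]=T\wedge\inf\big\{t:\|Y[\sigma]_t\|_{1/2}+\|Z\|_{L^{2p}_tC^{-\beta}}+\|\ZZ\|_{L^p_tC^{-2\beta}}\ge R\big\}
\]
satisfy $\PP(\tau_R[\sigma]<T)\to0$ as $R\to\infty$, uniformly in $\sigma$ and in the stochastic basis.
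\end{proposition}

\begin{proof}
By \eqref{schauder} and the contraction principle, there is a unique maximal solution. It is adapted, and it continues as long as $\|Y\|_{1/2}$ stays bounded. Write $v=Y_u$ and $z=Z_u$. Then $v$ is continuous with values in $C^{3/5}\subset H^{1/2}$, and
\[
\partial_tv=\Delta v-\Ler\nabla\cdot(v\otimes v+2v\otimes_sz+\ZZ_u),\qquad v(0)=0 .
\]

\emph{Step 1: an energy estimate.} Fix $\Xi\ge1$ and $\lambda\ge2$, and suppose that
\begin{equation}\label{good}
\|Z\|_{L^{2p}_TC^{-\beta}}+\|\ZZ\|_{L^p_TC^{-2\beta}}+\|H^\lambda\|_{L^p_TC^{-2\beta}}\le\Xi .
\end{equation}
Let $I=[s_1,s_2]$ lie in the interval of existence, and put
\[
\|f\|_X=\|f\|_{L^\infty(I;L^2)}+\|f\|_{L^4(I;H^{1/2})},\qquad z^\lambda=P_{\lambda^{-2}}z .
\]
Split $v=h+w$ on $I$, where $h(s_1)=0$ and
\begin{align*}
\partial_th&=\Delta h-\Ler\nabla\cdot\big(2v\otimes_s(z-z^\lambda)+\ZZ_u\big),\\
\partial_tw&=\Delta w-\Ler\nabla\cdot\big(v\otimes v+2v\otimes_sz^\lambda\big).
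\end{align*}
We have $\|z-z^\lambda\|_{-2\beta}\lesssim\lambda^{-\beta}\|z\|_{-\beta}$. By \eqref{products}, the stress in the equation for $h$ has norm $O(\Xi(1+\lambda^{-\beta}\|v\|_X))$ in $L^q(I;H^{-3\beta})$, where $1/q=1/4+1/p$. The operator $P_r\Ler\nabla\cdot$ maps $H^{-3\beta}$ to $L^2$ with norm $O(r^{-23/40})$, and to $H^{1/2}$ with norm $O(r^{-33/40})$. H\"older's and Young's inequalities give $\|h\|_X\lesssim\Xi(1+\lambda^{-\beta}\|v\|_X)$.

Assume now that $\|v\|_X\le\lambda^\beta$, so that $\|h\|_X\lesssim\Xi$. The stress in the equation for $w$ lies in $L^2(I\times\T^2)$, so the energy identity holds. Since $\int w\otimes w:\nabla w=0$,
\[
\frac{\dd}{\dd t}\|w\|_{L^2}^2+\|\nabla w\|_{L^2}^2\lesssim\|w\|_{L^4}^2\|h\|_{L^4}^2+\|h\|_{L^4}^4+\int|v|^2|z^\lambda|^2 .
\]
By Lemma \ref{lem:frozen}(2) and \eqref{products},
\[
\int|v|^2|z^\lambda|^2\le c_0\log\lambda\,\|v\|_{L^2}^2+C\|H^\lambda\|_{-2\beta}\|v\|_{L^2}\|v\|_{H^{1/2}} .
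\]
Use also $\|w\|_{L^4}^2\lesssim\|w\|_{L^2}\|\nabla w\|_{L^2}$, the embedding $H^{1/2}\subset L^4$ and Young's inequality. We obtain
\[
\frac{\dd}{\dd t}\|w\|_{L^2}^2+\frac12\|\nabla w\|_{L^2}^2\le\Big(c_1\log\lambda+C\big(1+\|h\|_{H^{1/2}}^4+\|H^\lambda\|_{-2\beta}^2\big)\Big)\big(\|w\|_{L^2}^2+C\Xi^2\big),
\]
where $c_1$ does not depend on $\Xi$ or $\lambda$. Let $s_*=\beta/c_1$. If $|I|\le s_*$, Gronwall's lemma gives
\begin{equation}\label{energy}
\|v\|_X\le C_\Xi\,\lambda^{\beta/2}\big(1+\|v(s_1)\|_{L^2}\big).
\end{equation}

\emph{Step 2: iteration.} Let $n=\lceil T/s_*\rceil$, which does not depend on $\Xi$. Choose deterministic numbers $2=\lambda_0<\lambda_1<\dots<\lambda_n$ such that
\[
C_\Xi\lambda_k^{\beta/2}(1+\lambda_{k-1}^\beta)<\lambda_k^\beta .
\]
By Lemma \ref{lem:frozen}, the bound \eqref{good} holds for all of $\lambda_1,\dots,\lambda_n$ outside an event of probability $O(n\Xi^{-p})$. We work outside this event. The norm $\|v\|_X$ is continuous in $s_2$. So \eqref{energy} and induction on $k$ give $\|v\|_X\le\lambda_k^\beta$ on the part of $[(k-1)s_*,ks_*]$ where the solution exists. In particular, $\|v\|_{L^4(H^{1/2})}\le C_\Xi$ on the whole interval of existence.

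\emph{Step 3: the H\"older norm.} Let $y=\|v\|_{1/2}$. Interpolation gives $\|v\|_\infty^2\lesssim\|v\|_{-1/2}\,y\lesssim\|v\|_{H^{1/2}}\,y$. Hence
\[
y(t)\lesssim\Xi+\int_0^t\Big((t-s)^{-3/4}\|v_s\|_{H^{1/2}}+(t-s)^{-4/5}\|z_s\|_{-\beta}\Big)y(s)\,\dd s .
\]
By the Hardy--Littlewood--Sobolev and Young inequalities, this integral operator has norm $O(\|v\|_{L^4(I;H^{1/2})}+|I|^{1/10}\Xi)$ on $L^p(I)$, for any interval $I$. Divide the interval of existence into at most $C_\Xi$ pieces on which this norm is small. Treating the pieces one after another gives $\|y\|_{L^p}\le C_\Xi$. Then \eqref{schauder} gives $\sup_ty(t)\le C_\Xi$.

The equation for $Y_\rho$ is linear once $v$ is known. So \eqref{schauder} and Gronwall's lemma give $\sup_t\|Y_\rho(t)\|_{1/2}\le C_\Xi$. Letting $\Xi\to\infty$ proves global existence and the claim about $\tau_R[\sigma]$.

\emph{Step 4: the maximum principle.} For $t>0$ the function $P_t\rho_0$ is smooth, so $\ZZ_\rho=z\,P\rho_0$ is a classical product. Thus, with $u=z+v$,
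\[
Y_\rho(t)=-\int_0^tP_{t-s}\nabla\cdot\big(u_sY_\rho(s)+u_sP_s\rho_0\big)\,\dd s .
\]
We have $\|u_sP_s\rho_0\|_{-2\beta}\lesssim s^{-3\beta/2}\|u_s\|_{-2\beta}$ and $3\beta/2+1/p<1/10$. By \eqref{schauder} and Gronwall's lemma, the solution of this linear equation depends continuously on $u\in L^p_TC^{-2\beta}$. Approximate $u\in L^p_TC^{-\beta}$ in that space by smooth divergence free fields. The classical maximum principle then gives $\rho_-\le\rho[\sigma]\le\rho_+$.
\end{proof}

\subsection{Existence and uniqueness}

Let $Z+Y$ and $Z'+Y'$ be approximate solutions driven by the same $\cW$, with data $(V_0,A,\cC,\cE)$ and $(V_0',A',\cC',\cE')$. Put
\[
D_t=\sup_{s\le t}\|Y_s-Y'_s\|_{1/2}.
\]

\begin{proposition}\label{prop:stab}
Let $\tau\le T$ be a stopping time and let $R\ge1$. Assume that, for $t\le\tau$, each of
\[
\|V_0\|_{-\kappa},\quad\|V'_0\|_{-\kappa},\quad\|A_t\|,\quad\|Y_t\|_{1/2},\quad\|Y'_t\|_{1/2},\quad\|Z\|_{L^{2p}_tC^{-\beta}},\quad\|Z'\|_{L^{2p}_tC^{-\beta}}
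\]
is at most $R$. Assume also that, for some process $\zeta\ge0$,
\begin{equation}\label{closure}
\|A_t-A'_t\|+\|\cC_t-\cC'_t\|_{-2\beta}\le RD_t+\zeta_t\qquad\text{for a.e. }t\le\tau .
\end{equation}
Define
\[
\mathfrak e=\|V_0-V_0'\|_{-\kappa}+\Big(\E\sup_{t\le\tau}\|\cE_t-\cE'_t\|_{1/2}^{2p}+\E\int_0^\tau\zeta_t^{2p}\,\dd t\Big)^{1/(2p)} .
\]
Then
\begin{align*}
\E\Big[D_\tau^p+\|Z-Z'\|^p_{L^p_\tau C^{-\beta}}+\sup_{t\le\tau}\|Z_t-Z'_t\|^p_{H^{-3}}\Big]&\le C_R\,\mathfrak e^p,\\
\E\|Z-Z'\|^{2p}_{L^{2p}_\tau C^{-\beta}}&\le C_R(\mathfrak e^p+\mathfrak e^{2p}).
\end{align*}
\end{proposition}

\begin{proof}
Fix $t$ and let $\tau_t=t\wedge\tau$. Subtract the two equations \eqref{Yeq}, apply \eqref{schauder} and take $p$-th powers. Gronwall's lemma, with the integrable weight $1+\|Z_s\|_{-\beta}^p$, gives the pathwise bound
\[
D_{\tau_t}^p\le C_R\Big(\|Z-Z'\|^p_{L^p_{\tau_t}C^{-\beta}}+\|\ZZ-\ZZ'\|^p_{L^p_{\tau_t}C^{-2\beta}}+\sup_{s\le\tau}\|\cE_s-\cE'_s\|_{1/2}^p\Big).
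\]
To estimate the right-hand side, write
\[
\cJ_0[Z,A]-\cJ_0[Z',A']=\cJ_0[Z-Z',A]+\cJ_0[Z',A-A'].
\]
By the Cauchy--Schwarz inequality,
\[
\int_0^{\tau_t}\|Z'\|_{-\beta}^p\|A-A'\|^p\,\dd s\le R^p\Big(\int_0^{\tau_t}\|A-A'\|^{2p}\,\dd s\Big)^{1/2}.
\]
The terms containing only the initial values differ by $O(Rs^{-\kappa}\|V_0-V_0'\|_{-\kappa})$ in the supremum norm at time $s$. Lemma \ref{lem:stoch} and \eqref{closure} now yield
\[
\E\Big[D_{\tau_t}^p+\|Z-Z'\|^p_{L^p_{\tau_t}C^{-\beta}}\Big]\le C_R\,\mathfrak e^p+C_R\,\E\Big(\int_0^{\tau_t}D_s^{2p}\,\dd s\Big)^{1/2}.
\]
Since $D$ is nondecreasing, the last term is at most
\[
\frac12\E D_{\tau_t}^p+C_R\int_0^t\E D_{s\wedge\tau}^p\,\dd s .
\]
As $D_\tau\le2R$, we may absorb the first of these terms and apply Gronwall's lemma. This bounds the first two terms in the statement.

Next, $Z_t=V_0+\int_0^t\Delta Z_s\,\dd s+M_t$, where $\langle M_t,\phi\rangle=\int_0^t\langle A_s\phi,\dd\cW_s\rangle$, and similarly for $Z'$. The embedding $H^3\subset H^\kappa$ is Hilbert--Schmidt. Hence $Z$ and $Z'$ are continuous in $H^{-3}$, and the Burkholder--Davis--Gundy inequality gives the bound in $H^{-3}$. The last assertion follows from Lemma \ref{lem:stoch} with $q=2p$, from \eqref{closure}, and from $D_\tau^{2p}\le(2R)^pD_\tau^p$.
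\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spde}]
Let $\sigma,\sigma'\in\fS$, and consider $Z[\sigma]+Y[\sigma]$ and $Z[\sigma']+Y[\sigma']$ up to the time $\tau=\tau_R[\sigma]\wedge\tau_R[\sigma']$, with $R$ large. Suppose that
\begin{equation}\label{sigmadiff}
\|\sigma_t-\sigma'_t\|_\infty\le CD_t+\zeta^0_t\qquad\text{for }t\le\tau .
\end{equation}
By Lemma \ref{lem:frozen}(3) and Young's inequality, \eqref{closure} then holds with $\|\zeta\|_{L^{2p}(0,\tau)}\lesssim\|\zeta^0\|_{L^{2p}(0,\tau)}$.

For two solutions with the same $\rho_0$, the bound \eqref{sigmadiff} holds with $\zeta^0=0$. Apply Proposition \ref{prop:stab} and let $R\to\infty$. This gives pathwise uniqueness and continuity in $u_0$.

For existence, define $\sigma^n\in\fS$ by the delayed equation
\[
\sigma^n_t=\rho[\sigma^n]_{(t-1/n)^+}.
\]
The restriction of $\rho[\sigma]$ to $[0,t]$ depends only on the restriction of $\sigma$ to $[0,t]$. So Proposition \ref{prop:global} determines $\sigma^n$ successively on intervals of length $1/n$. By \eqref{timeholder}, for $t\le\tau_R[\sigma^n]$,
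\[
\|\sigma^n_t-\rho[\sigma^n]_t\|_\infty\le C\min\big(1,(nt)^{-1}\big)+C_Rn^{-1/10}.
\]
The right-hand side tends to zero in $L^{2p}(0,T)$. Hence \eqref{sigmadiff} holds for the pair $\sigma^n,\sigma^{n'}$ with a small $\zeta^0$. By Propositions \ref{prop:global} and \ref{prop:stab}, $Y[\sigma^n]$ is a Cauchy sequence in probability in $C([0,T];C^{1/2})$.

Let $Y$ be its limit, and put $\rho=P\rho_0+Y_\rho\in\fS$. Then $\|\sigma^n-\rho\|_\infty\to0$ in $L^{2p}(\Omega\times[0,T])$. Proposition \ref{prop:stab}, applied to $\sigma^n$ and $\rho$, shows that $Y=Y[\rho]$. So $Z[\rho]+Y$ is a solution. Each approximation is adapted to $W$, and its law does not depend on the stochastic basis. The same is therefore true of the solution.
\end{proof}

\subsection{Identification of the limit}

We first build a white noise $W$ out of the Brownian motions of the vortices. Divide $\T^2$ into equal squares $Q$ of side $\ell\asymp N^{-\kappa}$. Let $\psi_Q$ be the average of $\psi$ over $Q$, and let $\Pi\psi=\sum_Q\psi_Q\mathbf 1_Q$. Let $Q(i)$ be the square that contains $X_i(t)$. Let $\Pi'_t\psi$ be equal to $\Pi\psi$ on the squares that contain a vortex at time $t$, and to zero on the others.

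Take a cylindrical Wiener process $W'$ on $L^2(\T^2;\R^2)$, independent of the $B_i$. Put $\cH=\R^{2N}\oplus L^2(\T^2;\R^2)$ and $\cW=((B_i)_i,W')$. Define $O_t:L^2(\T^2;\R^2)\to\cH$ by
\[
O_t\psi=\bigg(\Big(\frac{a_i\,\psi_{Q(i)}}{\sqrt{(\rho^N_t)_{Q(i)}}}\Big)_{1\le i\le N},\ \psi-\Pi'_t\psi\bigg),\qquad(\rho^N_t)_Q=\frac{\rho^N_t(Q)}{|Q|}.
\]
Each $O_t$ is an isometry. By L\'evy's theorem, $\langle W_t,\psi\rangle=\int_0^t\langle O_s\psi,\dd\cW_s\rangle$ defines a cylindrical Wiener process in the filtration of $\cW$. Moreover,
\begin{equation}\label{match}
O_t\big(\sqrt{\Pi\rho^N_t}\;\Pi\psi\big)=\big((a_i\psi_{Q(i)})_i,\,0\big).
\end{equation}

Let $V=(u,\rho)=Z+Y$ be the solution of \eqref{limit} driven by $W$. With respect to $\cW$, it is an approximate solution with data $(V_0,A,\cC[\rho],0)$, where $A=OA[\rho]$. We compare it with $\bar V=Z^N+Y^N$, regarding $A^N$ as $\cH$-valued. Put $D_t=\sup_{s\le t}\|Y_s-Y^N_s\|_{1/2}$ and
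\[
\varsigma=\inf\big\{t\le T:D_t+\|Z-Z^N\|_{L^{2p}_tC^{-\beta}}\ge1\big\},\qquad\tau=\tau_R[\rho]\wedge\vartheta^N\wedge\varsigma .
\]
By \eqref{filters},
\begin{equation}\label{initial}
\|\bar V_0-V_0\|_{-\kappa}\lesssim d_N+N^{-\delta}.
\end{equation}

\begin{lemma}\label{lem:closure}
For a.e.\ $t\le\tau$,
\[
\|A_t-A^N_t\|+\|\cC[\rho]_t-\cC^N_t\|_{-2\beta}\le CD_t+\zeta_t,
\]
where $\E\int_0^\tau\zeta_t^{2p}\,\dd t\le C_R(d_N+N^{-\delta})^{2p}$.
\end{lemma}

\begin{proof}
The bounds \eqref{morrey} hold on $[0,\tau]$. Note that $\ell^\kappa\asymp N^{-100\delta}$.

\emph{Step 1: the noise in the density equation.} Let $A^N_\rho\phi=A^N(0,\phi_\rho)$. By \eqref{AN} and Jensen's inequality,
\[
|A^N_\rho\phi|^2\lesssim N^{-1}\|\bar\rho\|_\infty\|\phi\|_{H^1}^2\lesssim N^{3\delta-1}\|\phi\|_{H^1}^2 .
\]
Moving the derivative onto $\chi$ instead, we get
\[
|A^N_\rho\phi|^2\lesssim N^{-2}\eps^{-4}\sum_i\int_{B(X_i,\eps)}|\phi|^2\lesssim N^{5\delta}\|\phi\|_{L^2}^2 .
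\]
By interpolation, $\|A^N_\rho\|\lesssim N^{(5\delta-\kappa)/2}\le N^{-\kappa/4}$. Let $\cI_\rho$ be the density component of $\cI[A^N]$. Lemma \ref{lem:stoch} gives
\begin{equation}\label{Irho}
\E\int_0^\tau\|\cI_\rho\|_{-\beta}^{2p}\,\dd t\lesssim N^{-\kappa p/2}.
\end{equation}

\emph{Step 2: the coarse-grained density.} Write
\[
\Pi\rho^N_t-\rho_t=\Pi(\rho^N_t-\bar\rho_t)+\Pi\big(P_t(\bar\rho_0-\rho_0)+\cI_\rho(t)+Y^N_\rho(t)-Y_\rho(t)\big)+(\Pi\rho_t-\rho_t).
\]
On a square $Q$, only the vortices within distance $\eps$ of $\partial Q$ contribute to the first term. By \eqref{morrey}, this term is $O(N^{3\delta-1/2}\ell^{-1})$. For the second term we use \eqref{initial} and the bound $\|\Pi f\|_\infty\lesssim\ell^{-\beta}\|f\|_{-\beta}$, which follows from $\|\ell^{-2}\mathbf 1_Q\|_{B^\beta_{1,1}}\lesssim\ell^{-\beta}$. The third term is at most $C\ell^\kappa\|\rho_t\|_\kappa\le C_R\ell^\kappa t^{-\kappa/2}$. Therefore
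\begin{equation}\label{coarse}
\|\Pi\rho^N_t-\rho_t\|_\infty\le CD_t+\zeta^0_t,\qquad\zeta^0_t=C_R\,t^{-\kappa/2}(d_N+N^{-\delta})+C\ell^{-\beta}\|\cI_\rho(t)\|_{-\beta}.
\end{equation}
By \eqref{Irho} and $\kappa p<1$, the process $\zeta^0$ satisfies the bound claimed for $\zeta$.

\emph{Step 3: the coefficients.} Let $\psi=\cT^*\phi_u$. By \eqref{match} and the isometry property,
\[
|A^N\phi-A\phi|\le|A^N_\rho\phi|+\Big(\sum_ia_i^2\big|\chi*\psi(X_i)-\psi_{Q(i)}\big|^2\Big)^{1/2}+\big\|\sqrt{\Pi\rho^N}\,\Pi\psi-\sqrt\rho\,\psi\big\|_{L^2}.
\]
Let $Q^*$ be the union of $Q$ and its eight neighbours. The Gagliardo form of the $H^\kappa$ norm gives
\[
\sum_Q\int_{Q^*}|\psi-\psi_Q|^2\lesssim\ell^{2\kappa}\|\psi\|_{H^\kappa}^2 .
\]
By Jensen's inequality, the middle term above is therefore $O(\|\bar\rho\|_\infty^{1/2}\ell^\kappa\|\psi\|_{H^\kappa})$. Since $\rho\ge\rho_-$, the last term is
\[
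O\big((\|\Pi\rho^N-\rho\|_\infty+\ell^\kappa)\|\psi\|_{H^\kappa}\big).
\]
Thus $\|A_t-A^N_t\|\lesssim D_t+\zeta^0_t+N^{-\delta}$.

\emph{Step 4: the covariations.} Consider first the second component of \eqref{CN}. The kernel $\Theta_r$ is odd. By \eqref{barkernels}, it is $O(\lambda^{-1}(\lambda+|x|)^{-4})$ with $\lambda=\sqrt r+\eps$. Apply Lemma \ref{lem:kernel} with $m\asymp N^{3\delta-1/2}$. The $C^{-2\beta}$ norm of this component is at most
\[
CN^{3\delta-1/2}\int_0^T(\sqrt r+\eps)^{2\beta-3}\,\dd r\lesssim N^{4\delta}\eps^{2\beta}\le N^{-\delta}.
\]
For the first component, write
\[
\widetilde\Sigma^\circ_r*\rho^N-\Sigma^\circ_r*\rho=\Sigma^\circ_r*(\Pi\rho^N-\rho)+\big(\widetilde\Sigma^\circ_r*\rho^N-\Sigma^\circ_r*\Pi\rho^N\big).
\]
By \eqref{Sigma} and \eqref{coarse}, the first term contributes $O\big(D_t+\int_0^t(t-s)^{\beta-1}\zeta^0_s\,\dd s\big)$.

We bound the second term in two ways. Since $\chi$ is radial, $\int\widetilde\Sigma^\circ_r=0$, exactly as in the proof of Lemma \ref{lem:frozen}. So Lemma \ref{lem:kernel} and \eqref{morrey} give the bound $O(N^{3\delta}r^{\beta-1})$ in $C^{-2\beta}$. On the other hand,
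\[
\|\nabla\Sigma_r\|_\infty\lesssim r^{-5/2},\qquad\|\widetilde\Sigma_r-\Sigma_r\|_\infty\lesssim\eps r^{-5/2},
\]
and $\rho^N$ and $\Pi\rho^N$ give the same mass to each square. This gives the bound $O(\ell r^{-5/2})$. Use the first bound for $r\le\ell^{1/2}$ and the second for $r>\ell^{1/2}$. The time integral is then $O(N^{3\delta}\ell^{\beta/2}+\ell^{1/4})=O(N^{-\delta})$. Young's inequality in time completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix a large $R$. By the definition of $\tau$, by \eqref{initial} and by Lemma \ref{lem:closure}, Proposition \ref{prop:stab} applies to $V$ and $\bar V$, with $R+2$ in place of $R$. Since $\|\cE^N_t\|_{1/2}\le N^{-\gamma}$ on $[0,\tau]$, we have
\[
\mathfrak e\le C_R(d_N+N^{-\gamma})\longrightarrow0 .
\]
Markov's inequality then gives $\PP(\varsigma\le\tau)\to0$. Also $\tau\le\tau^N_{R+2}$, so Proposition \ref{prop:micro} gives $\PP(\vartheta^N\le\tau)\to0$. Hence $\tau=\tau_R[\rho]$ with probability tending to one.

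It remains to remove the filter. The embeddings $H^3\subset C^1$ and $H^4\subset C^2$, and the evenness of $\chi$, give
\[
\|\bar V_t-V^N_t\|_{H^{-3}}\lesssim\eps+\sqrt N\eps^2\lesssim N^{-1/2}.
\]
On $[0,\tau]$ we also have \eqref{filters}. By Proposition \ref{prop:stab} and Markov's inequality, the upper limit in $N$ of the probability in the theorem is at most
\[
\sup_N\PP(\tau_R[\rho]<T)+C_RM^{-p}.
\]
Let $M\to\infty$, and then let $R\to\infty$ using Proposition \ref{prop:global}. This proves the quantitative statement. The law of $V$ does not depend on $N$, so convergence in distribution follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
In both cases, each component of $\Delta_jP_{1/N}V^N_0(x)$ is a sum of $N$ independent random variables. By \eqref{kernels}, the summands, the mean of the sum and the variance of the sum are bounded uniformly in $j$, $x$ and $N$. In case (2) we use here that $\int\Delta_jU_r=0$. By Rosenthal's inequality, all moments of the sum are uniformly bounded.

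By \eqref{bernstein} and compact embedding, the variables $P_{1/N}V^N_0$ are tight in the Polish space $\bigcap_{\alpha>0}C^{-\alpha}$. The central limit theorem and the law of large numbers, applied to Fourier coefficients, identify their limit as the stated $V_0$. By Skorokhod's theorem we may assume that \eqref{data} holds almost surely. The field $P_{1/N}V_0^N$ determines the configuration up to relabelling. So we may condition on it, apply Theorem \ref{thm:main}, and use dominated convergence. In case (2), $\rho$ is constant because we can take $\rho_-=\rho_+$.

In case (1) the positions are exchangeable, and their empirical measure is $\theta^{-2}\rho^N_t$. This gives the limit of the $k$-particle laws.

Finally, let $f_0$ be smooth and not constant. Choose a smooth $\phi$ with $\operatorname{curl}(\rho_0\nabla\phi)\not\equiv0$. We have
\[
\frac1t\langle\rho_t-P_t\rho_0,\phi\rangle=\frac1t\int_0^t\big\langle u_s,(P_s\rho_0+Y_\rho(s))\nabla P_{t-s}\phi\big\rangle\,\dd s .
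\]
The process $u$ is continuous in $H^{-3}$, and $\|Y_\rho(s)\|_{1/2}\to0$ as $s\downarrow0$. By Lemma \ref{lem:stoch}, $t^{-1}\int_0^t\|u_s\|_{-\beta}\,\dd s$ is bounded in probability. So, as $t\downarrow0$, the right-hand side converges in probability to $\langle u_0,\rho_0\nabla\phi\rangle$. By the choice of $\phi$, this is a Gaussian variable with positive variance. Hence $\langle\rho_t,\phi\rangle$ has positive variance for all small $t>0$, and $\E[\rho_t^{\otimes2}]\ne(\E\rho_t)^{\otimes2}$.
\end{proof}

\end{document}
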